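\documentclass{amsart}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cnstr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand\CC{\mathbb C}\newcommand\RR{\mathbb R}\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}\newcommand\NN{\mathbb N}\newcommand\PP{\mathbb P}
\newcommand\DD{\mathbb D}\newcommand\sph{\mathbb S}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}\newcommand\cH{\mathcal H}\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}\newcommand\cP{\mathcal P}\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}\newcommand\cX{\mathcal X}
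\newcommand\sG{\mathsf G}\newcommand\sK{\mathsf K}\newcommand\bE{\mathbf E}
\newcommand\Man{\mathrm{Man}}\newcommand\Sp{\mathrm{Sp}}\newcommand\pt{\mathrm{pt}}
\newcommand\id{\mathrm{id}}\newcommand\sh{\mathrm{sh}}\newcommand\MU{\mathrm{MU}}
\newcommand\SHhol{\mathbf{SH}^{\mathrm{hol}}}
\newcommand\iHom{\underline{\mathrm{Hom}}}
\DeclareMathOperator\Shv{Shv}\DeclareMathOperator\Fil{Fil}\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\Sym{Sym}\DeclareMathOperator\gr{gr}\DeclareMathOperator\End{End}
\DeclareMathOperator\cofib{cofib}\DeclareMathOperator*\colim{colim}

\title{Complex Analytic Motives and Hodge Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the stable motivic homotopy theory of complex manifolds, in the version without homotopy invariance. The category obtained from sheaves of spectra on complex manifolds by imposing excision for blowups and inverting the projective line is equivalent, by Hodge realization, to the category of spectra with a filtration on their complexification. Over a base manifold, the same construction gives sheaves of spectra glued to filtered modules over the de Rham complex.

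As applications, the motive of every compact complex manifold is a finite extension of Tate motives, every morphism between the rational Hodge structures of compact K\"ahler manifolds is motivic, and the six operations exist for all holomorphic maps of manifolds. The main step is an automatic continuity theorem: the algebraic cotangent complex of the sheaf of holomorphic functions has the same motive as the sheaf of holomorphic $1$-forms.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting the stage}

\subsubsection{Universal systems of coefficients}

Motivic homotopy theory organizes the cohomology theories on a category of geometric objects into one universal system of coefficients \cite{DG}. Magen has constructed such a system $\SHhol$ in complex analytic geometry, and has shown that Betti realization factors through it compatibly with the six operations \cite{Fundamentals,Magen,Gluing}. Two problems remain after that work. The first, raised in \cite[\S1.4]{Magen}, is to compare analytic realization with Hodge realization, and to define Hodge realization on analytic motives. The second is to treat arbitrary holomorphic maps: the proper maps of \cite{Magen} are by definition built from projective ones, whereas compact complex manifolds need not be algebraic in any sense.

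Behind both problems is a more basic one: \emph{what are complex analytic motives?} In this article we answer this question over every complex manifold.

\subsubsection{Homotopy invariance and the exponential map}

One axiom has to be changed first. The line $\CC$ is contractible in $\SHhol$, so $\CC^\times=\CC/\ZZ$ becomes the circle and $\PP^1$ becomes the $2$-sphere. The Tate twist is therefore trivial, and no functor on $\SHhol$ can recover the Hodge filtration on the homology of $\PP^1$. In algebraic geometry, Annala, Hoyois and Iwasa \cite{AI,AHI} have shown that homotopy invariance can be replaced by excision for blowups. We use their definition for complex manifolds.

\begin{defn}\label{defn:MS}
For a complex manifold $S$, let $\Man_S$ be the site of holomorphic submersions $X\to S$, with the topology of open covers. A sheaf of spectra on $\Man_S$ has \textbf{blowup excision} if it takes the blowup square of $X$ along $Z$ to a Cartesian square, for every closed embedding $Z\subseteq X$ in $\Man_S$. The category $\cM(S)$ of \textbf{holomorphic motivic spectra} is obtained from the category of these sheaves by $\otimes$-inverting $T=(\PP^1,\infty)$. We write $[X]\in\cM(S)$ for the motive of $X$, and $\cM=\cM(\pt)$.
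\end{defn}

By the general constructions of \cite{DG,Fundamentals}, $S\mapsto\cM(S)$ is a pullback formalism: for a submersion $f$, the functor $f^*$ has a left adjoint $f_\sharp$ satisfying base change and the projection formula. It is the initial stable one with open descent, blowup excision and invertible $T$.

\subsection{The classification of complex analytic motives}

The Hodge cohomology of a noncompact manifold is infinite-dimensional, so we need a derived category $\cV$ of complete complex vector spaces. It is generated by the spaces $P_m$ of functions holomorphic near the closed unit polydisc in $\CC^m$, and $P_m\otimes P_n\simeq P_{m+n}$. It contains the ordinary derived category of $\CC$ as a full subcategory. An elementary construction is given in Definition~\ref{defn:V}.

\begin{defn}
A \textbf{Hodge filtered spectrum} consists of a spectrum $K$, a filtered object $\cdots\to F^{1}\to F^0\to F^{-1}\to\cdots$ of $\cV$, and an equivalence $K\otimes\CC\simeq F^{-\infty}\coloneqq\colim F^n$. These form the symmetric monoidal category
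\[
\cH=\Sp\times_{\cV}\Fil\cV .
\]
Such an object is \textbf{finite} if $K$ is a finite spectrum, $F^n=0$ for $n\gg0$, and $\bigoplus_n\gr^nF$ is a perfect complex of $\CC$-vector spaces.
\end{defn}

A complex manifold determines a Hodge filtered spectrum, namely its stable homotopy type together with the Hodge filtration on its complex of compactly supported currents. Our main result says that this is a complete description of its motive.

\begin{thmX}\label{thmX:main}
Hodge realization is an equivalence of symmetric monoidal categories
\[
R:\cM\xrightarrow{\ \sim\ }\cH .
\]
\end{thmX}

Definition~\ref{defn:MS} involves no orientation, no linear structure, and no topology on any set of holomorphic maps. Thus the complex coefficients, their topology and the Hodge filtration are all forced by the three axioms. The relative statement is as follows.

\begin{thmX}\label{thmX:rel}
For every complex manifold $S$, the symmetric monoidal category $\cM(S)$ is equivalent to the category of triples $(K,F,\alpha)$, where
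\begin{enumerate}
\item $K$ is a sheaf of spectra on $S$,
\item $F\in\Shv(S;\Fil\cV)$ is a module over the filtered de Rham algebra $\Omega_S^{\geq *}$, and
\item $\alpha$ is an equivalence $K\otimes\CC\simeq F^{-\infty}$.
\end{enumerate}
\end{thmX}

These triples have the form of the data underlying a Hodge module \cite{Saito}, with the filtered $D$-module replaced by its de Rham complex, and with no weight or finiteness conditions.

\subsection{Applications to compact manifolds and the six operations}

For compact manifolds no functional analysis remains in the answer.

\begin{thmX}\label{thmX:compact}
The following subcategories of $\cM\simeq\cH$ coincide: the finite Hodge filtered spectra, the thick subcategory generated by the objects $T^n$ for $n\in\ZZ$, and the thick subcategory generated by the objects $[X]\otimes T^n$ with $X$ compact. In particular, every compact complex manifold has a dualizable motive.

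If $X$ and $Y$ are compact K\"ahler manifolds, a graded map $H_*(X;\QQ)\to H_*(Y;\QQ)$ is induced by a map $[X]_\QQ\to[Y]_\QQ$ if and only if it is a morphism of Hodge structures. Moreover $[X]_\QQ\simeq[Y]_\QQ$ if and only if these graded Hodge structures are isomorphic.
\end{thmX}

The second part is the Hodge conjecture for analytic motives. The corresponding statement about Chern classes of coherent sheaves on K\"ahler manifolds is false \cite{Voisin}. Theorems~\ref{thmX:main} and~\ref{thmX:compact} settle the first problem above in a strong form: once homotopy invariance is dropped, the analytic realization of a smooth proper variety \emph{is} its Hodge realization. The next result settles the second problem for manifolds.

\begin{thmX}\label{thmX:six}
Every holomorphic map of manifolds $f:X\to S$ induces a colimit-preserving $\cM(S)$-linear functor $f_!:\cM(X)\to\cM(S)$, with right adjoint $f^!$, and the following hold.
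\begin{enumerate}
\item \textbf{Functoriality:} The functors $f_!$ are compatible with composition. We have $f_!\simeq f_*$ if $f$ is proper, and $f_!\simeq f_\sharp$ if $f$ is an open embedding.
\item \textbf{K\"unneth formula and base change:} If $g:S'\to S$ is transverse to $f$, with base changes $f',g'$, then $\cM(X\times_SS')\simeq\cM(X)\otimes_{\cM(S)}\cM(S')$ and $g^*f_!\simeq f'_!g'^*$.
\item \textbf{Duality:} If $f$ is a submersion of relative dimension $d$, there is an object $\omega_f$, locally equivalent to $T^d$, such that $f_\sharp\simeq f_!(\omega_f\otimes-)$ and $f^!\simeq\omega_f\otimes f^*$.
\end{enumerate}
\end{thmX}

We do not treat singular spaces or stacks. Since manifolds do not have all fibre products, we state the six operations in this form and not as a functor on a category of spans.

\subsection{Comparison with previous work}

Ayoub \cite{Ayoub} showed that contracting the disc gives ordinary sheaves of spectra. Beilinson's absolute Hodge complexes \cite{Beilinson} and the Hodge filtered cohomology theories of Hopkins and Quick \cite{HQ} are defined by gluing constructions like that of $\cH$, and Hodge realizations of algebraic motives are constructed in \cite{Drew,Tubach}. To our knowledge, no universal property of the target category was known. A result of a similar kind is the conjecture discussed by Clausen \cite{Clausen}, which relates Deligne cohomology to an analytic form of algebraic $K$-theory. For algebraic motivic spectra without homotopy invariance, Atiyah duality is proved in \cite{Atiyah} and a six-functor formalism is constructed in \cite{Zhang}; we use neither.

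From algebraic geometry we use only the results of \cite{AHI,Hoyois} recalled in Theorem~\ref{thm:alg}, together with the formalism of \cite{AI}. Construction~\ref{cnstr:gysin} is Longke Tang's construction of Gysin maps (see \cite[\S2]{Atiyah} and \cite[\S4]{Hoyois}), carried out for manifolds. Section~\ref{S:summable} adapts ideas of Clausen and Scholze to Lawvere's bornological topos: the gaseous completeness condition, the formula for the associated localization, the presentation of $\RR$ by integral power series \cite{Stacks}, and the use of trace-class maps \cite{Complex}. The idempotence of rings of holomorphic functions over polynomial rings goes back to Taylor \cite{Taylor}. We treat $\cM$ as a one-parameter deformation of $\Sp$, as is done for $p$-complete cellular motivic spectra in \cite{GWX}.

\subsection{Outline}

In Section~\ref{S:prelim} we define a map $\theta:T\to S^2$. We then study $\cM$ modulo $\theta$ and with $\theta$ inverted.
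\begin{enumerate}
\item In Section~\ref{S:rigidity} we identify the cofibre of $\theta$ with the motive of the sheaf $\cO$.
\item In Section~\ref{S:gysin} we prove a motivic Cauchy formula. It shows that inclusions of discs are of trace class, and that $\cM[\theta^{-1}]\simeq\Sp$.
\item In Section~\ref{S:summable} we construct $\cV$ and the functor $R$.
\item In Section~\ref{S:continuity} we prove automatic continuity, and use it to compute the cohomology theory represented by the motive of $\cO$.
\end{enumerate}
Theorems~\ref{thmX:main} and~\ref{thmX:rel} are deduced in Section~\ref{S:class}, and Theorems~\ref{thmX:compact} and~\ref{thmX:six} in Section~\ref{S:apps}. Appendix~\ref{S:app} contains three formal lemmas.

\subsection{Notations and Conventions}

Categories are $\infty$-categories \cite{HTT,HA}, and tensor products are derived. We write $\hom$ for mapping spectra, $\iHom$ for internal homs, and $E^\vee=\iHom(E,1)$. ``Generated'' means generated under colimits and shifts. Manifolds are Hausdorff, second countable and of bounded dimension. The open disc of radius $r$ is $\DD_r$, and $\DD=\DD_1$.

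We write $\cX$ for the category of sheaves of spectra on $\Man=\Man_\pt$, and $\Sigma^\infty:\cX\to\cM$ for the canonical functor. Sheaves of abelian groups on $\Man$, such as $\cO$ and $\Omega^n$, are viewed as objects of $\cX$, and $\Omega^n=0$ for $n<0$. Cotangent complexes are denoted $L_{B/A}$. They occur only for $\QQ$-algebras, and they are preserved by colimit-preserving symmetric monoidal functors.

\section{Preliminaries}\label{S:prelim}

\subsection{Stalks and shapes}

The \emph{levels} of $E\in\cM(S)$ are the sheaves $E_n:X\mapsto\hom([X],T^n\otimes E)$, for $n\in\ZZ$.

\begin{lem}\label{lem:stalks}
The stalks of the levels form a jointly conservative family of colimit-preserving functors on $\cM(S)$. In particular, $\cM(S)$ is generated by the objects $[U\times\DD^m]\otimes T^n$ with $U\subseteq S$ open, and the unit of $\cM$ is compact.
\end{lem}
\begin{proof}
By \cite[\S1]{AI}, $\cM(S)$ is the category of those symmetric $T$-spectra of sheaves whose levels have blowup excision and satisfy $E_n\simeq\iHom(T,E_{n+1})$. Both conditions are expressed by finite limits of direct images along proper maps, and such direct images preserve colimits \cite{Volpe}. Hence colimits are computed levelwise. Stalks detect equivalences because manifolds have finite covering dimension \cite[\S7.2]{HTT}.
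\end{proof}

Let $\Pi X$ be the unreduced suspension spectrum of the topological space $X$.

\begin{lem}[cf.\ \cite{Ayoub}]\label{lem:shape}
The functor $\Pi:\cX\to\Sp$ is the symmetric monoidal localization at the maps $X\times\DD\to X$, and its right adjoint is the constant sheaf functor. The localization of $\cM$ at the tensor ideal generated by the fibre of $[\DD]\to1$ is also $\Sp$.
\end{lem}
\begin{proof}
The constant sheaf with value $K$ is $X\mapsto\hom(\Pi X,K)$, which is $\DD$-invariant. Conversely, every stalk of a $\DD$-invariant sheaf $F$ is $F(\pt)$, so $F$ is constant. The last statement holds since blowup squares are homotopy pushouts and $\Pi T=S^2$ is invertible.
\end{proof}

The unit of this localization gives a symmetric monoidal transformation $\sh:[X]\to\Pi X\otimes1$ in $\cM$.

\begin{defn}
Let $\theta=\sh:T\to S^2$. Putting $1(n)=T^n[-2n]$, we also view $\theta$ as a map $1(1)\to1$, with cofibre $1/\theta$.
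\end{defn}

We freely identify $T$ with the fibre of $[\PP^1]\to1$.

\begin{lem}\label{lem:PGL}
The group $\mathrm{PGL}_2(\CC)$ acts trivially on $[\PP^1]$ in the homotopy category of $\cM$. In particular, any two points of $\PP^1$ define homotopic maps $1\to[\PP^1]$.
\end{lem}
\begin{proof}
The action preserves the projection to $1$, so it is triangular on $[\PP^1]=1\oplus T$. The ring $\pi_0\End(T)=\pi_0\End(1)$ is commutative, so the action factors through a solvable group. But $\mathrm{PGL}_2(\CC)$ is perfect.
\end{proof}

\subsection{Input from algebraic geometry}

Analytification preserves products and blowup squares, and takes Nisnevich covers to covers. It therefore induces a colimit-preserving symmetric monoidal functor to $\cM$ from the category $\mathrm{MS}_\CC$ of algebraic motivic spectra. Applying this functor to \cite[Theorem 5.3]{AHI}, to \cite[Theorem 1.4]{Hoyois}, and to the projective bundle formula of \cite[\S6]{AHI}, gives the following.

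\begin{thm}[Annala--Hoyois--Iwasa, Hoyois]\label{thm:alg}\hfill
\begin{enumerate}
\item The map $\colim_n[\PP^n]\to[B\cO^\times]$ classifying $\cO(1)$ is an equivalence in $\cM$.
\item Rationally, there is a class $c:[B\cO^\times]\to T$ that restricts to the projection $[\PP^1]\to T$. Its powers give equivalences $[\PP^n]\simeq\bigoplus_{i=0}^nT^i$, with $c^n$ inducing $[\PP^n]/[\PP^{n-1}]\simeq T^n$. On $\PP^n$ we have $c(\cO(2))\equiv 2c$ modulo $c^2$.
\item Rationally, the swap automorphism of $T\otimes T$ is the identity, so that $\Sym^nT\simeq T^n$.
\end{enumerate}
\end{thm}

\section{Rigidity and the Exponential Sequence}\label{S:rigidity}

Let $H=\Sigma^\infty\cO$, which is a commutative algebra in $\cM$. This section is devoted to the following result.

\begin{thm}\label{thm:cofibre}
There is an equivalence $1/\theta\simeq H$ under $1$.
\end{thm}

We treat finite and rational coefficients separately.

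\begin{lem}[Rigidity]\label{lem:rigid}
The object $1/\theta$ is rational.
\end{lem}
\begin{proof}
Put $A=1/\theta$ and fix a prime $p$. Let $Y_1=B\ZZ[1/p]$ be the telescope of circles, and let $Y=Y_1\cup Y_2$ be obtained by attaching a $2$-cell $Y_2$ along $B\ZZ$. The reduced cohomology of $Y_1$ vanishes with coefficients in any abelian group killed by $p^2$. The group $\pi_1Y=\ZZ[1/p]/\ZZ$ acts on $\PP^1$ through the character $\chi(x)=e^{2\pi ix}$. This gives maps of $\cM$-valued local systems on $Y$,
\[
1\xrightarrow{\ e\ }T_\chi\xrightarrow{\ \theta\ }S^\chi ,
\]
where $e$ is the point $0$ and $S^\chi$ is the sphere bundle compactifying the topological line bundle $\chi$. The composite is the topological Euler class of $\chi$. Consider the induced maps
\[
1\xrightarrow{\ f\ }T_\chi/p\xrightarrow{\ g\ }S^\chi\otimes A/p .
\]
By Lemma~\ref{lem:PGL}, $f$ is null over a point, and $\pi_1Y_1$ acts trivially on the homotopy groups of $\hom(1,T/p)$. These groups are killed by $p^2$, so $f$ is null over $Y_1$. The map $g$ is null over the contractible space $Y_2$, by the definition of $A$. Hence $gf$ lifts to cohomology relative to $Y_1\cup Y_2=Y$, and so is null.

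Let $B=\hom(1,\MU\otimes A/p)$, and let $u\in\pi_0B$ be the canonical class. By the Thom isomorphism, $c_1(\chi)\cdot u=0$ in $\widetilde B^2(Y)$. Since $\chi|_{Y_1}$ factors through $B\RR$, the bundle $\chi$ is pulled back from a bundle of degree $\pm1$ on $Y/Y_1=S^2$. Moreover $\widetilde B^2(Y)=\widetilde B^2(S^2)=\pi_0B$. Thus $u=0$, which means that the unit $1\to\MU/p\otimes1$ is divisible by $\theta$. As $\MU/p$ has a unital multiplication, $\theta\otimes\MU/p$ is a split epimorphism. But $\theta^2$ is null on $A$ by Lemma~\ref{lem:theta}, so $\MU\otimes A/p=0$.

The object $A/p$ is compact, so $\MU\otimes\End(A/p)=0$. By the nilpotence theorem \cite[Theorem 1]{DHS}, the kernel of the $\MU$-Hurewicz map of a ring spectrum consists of nilpotent elements. Hence $\End(A/p)=0$.
\end{proof}

We identify $\cO^\times\otimes\QQ$ with $\cO/\QQ$ by $f\mapsto e^{2\pi if}$. The line bundle $\cO(1)$ then defines a map $T\to(\cO/\QQ)[1]$ in $\cX$.

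\begin{lem}\label{lem:Gm}
The induced map $T_\QQ\to\Sigma^\infty(\cO/\QQ)[1]$ is an equivalence.
\end{lem}
\begin{proof}
We work rationally and with reduced motives. The map factors as
\[
T\to\colim_n[\PP^n]\simeq[B\cO^\times]\to\Sigma^\infty(\cO/\QQ)[1],
\]
where the last arrow comes from the Postnikov truncation in $\cX$. Squaring the homogeneous coordinates, and squaring on $\cO^\times$, define an endomorphism $\psi$ of this diagram.

By Theorem~\ref{thm:alg}(2), $\psi$ acts on $[\PP^n]/[\PP^{n-1}]$ by $2^n$. It also acts by $2^n$ on the $n$th rational homology sheaf $\Lambda^n(\cO/\QQ)$ of $B\cO^\times$. So $\psi-2$ is invertible on the cofibres of both arrows, hence on the cofibre $C$ of the composite. It is null on the source and the target of the composite, so it is also nilpotent on $C$. Thus $C=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cofibre}]
The composite $T\to(\cO/\QQ)[1]\to\QQ[2]$ is the topological Chern class of $\cO(1)$, which is $\pm\theta$. Lemma~\ref{lem:Gm} therefore gives $(1/\theta)_\QQ\simeq H$, and we conclude by Lemma~\ref{lem:rigid}.
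\end{proof}

\section{Gysin Maps and Discs}\label{S:gysin}

Trace-class maps are recalled in Appendix~\ref{S:app}. Our goal here is the following.

\begin{thm}\label{thm:discs}\hfill
\begin{enumerate}
\item For $r<s$, the map $[\DD_r^m]\to[\DD_s^m]$ is of trace class.
\item The functor $\Sp\to\cM[\theta^{-1}]$ is an equivalence.
\end{enumerate}
\end{thm}

\begin{cnstr}\label{cnstr:gysin}
Using Lemma~\ref{lem:PGL}, fix a homotopy $h$ between the points $0,1:1\to[\PP^1]$. Let $f:X\to\PP^1$ be transverse to $0$, let $Z=f^{-1}(0)$, and let $D_f$ be the blowup of $X\times\PP^1$ along $Z\times0$. Its exceptional divisor is $Z\times\PP^1$, so blowup excision gives a fibre sequence
\[
[Z]\otimes T\xrightarrow{\ \iota\ }[D_f]\to[X]\otimes[\PP^1].
\]
The sections $X\times0$ and $X\times1$ lift to maps $i_0,i_1:X\to D_f$, and $h$ determines a lift $[X]\to[Z]\otimes T$ of $i_1-i_0$. This lift is natural for maps over $\PP^1$ and commutes with products by manifolds. Naturality for $X\setminus Z\to X$ makes it a map
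\[
g_f:[X]/[X\setminus Z]\to[Z]\otimes T .
\]
We put $g=g_{\id}$. For any holomorphic map $\phi:X\to Y$, naturality for $(\phi,f):X\to Y\times\PP^1$ gives
\begin{equation}\label{eqn:support}
([Y]\otimes g)\circ(\phi,f)\simeq(\phi|_Z\otimes T)\circ g_f:[X]/[X\setminus Z]\to[Y]\otimes T .
\end{equation}
In particular, the left side depends only on $\phi|_Z$.

The same construction applies to the functor $X\mapsto\Pi X\otimes1$ with the homotopy $\sh(h)$, and $\sh$ intertwines the two. Hence $\theta\circ g$ factors through $\sh$.
\end{cnstr}

\begin{lem}\label{lem:normal}
The composite $\epsilon:T\to[\PP^1]/[\PP^1\setminus0]\xrightarrow{g}T$ is an equivalence.
\end{lem}
\begin{proof}
The formula $(w,t)\mapsto[wt:t:w]$ defines a map $D_{\id}\to\PP^2$. It is constant on $i_0$, and it embeds both the exceptional divisor and $i_1$ as lines. The relation $\iota\epsilon\simeq(i_1-i_0)|_T$ therefore gives $j_1\epsilon\simeq j_2$, where $j_1,j_2:T\to[\PP^2]$ come from linear embeddings.

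Composing with $c$ shows that $\epsilon$ is a rational equivalence. By Lemma~\ref{lem:rigid} it is an equivalence modulo $\theta$. Composing with $\sh$ shows that $\theta\epsilon-\theta$ is killed by $S^2\to\Pi\PP^2$, so it factors through the topological Hopf map. That map is nilpotent, so $\epsilon-1$ is nilpotent after inverting $\theta$. We conclude by Lemma~\ref{lem:theta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discs}]
(1) Trace-class maps are closed under tensor products, so assume $m=1$. Put $V=\DD_r$ and $U=\DD_s$, with inclusion $j$, and
\[
N=[U]/[U\setminus\overline V]\simeq[\PP^1]/[\PP^1\setminus\overline V].
\]
The collapse map and the diagonal give a copairing $T\to N\to N\otimes[U]$. The function $f(a,w)=w-a$ on $V\times U$, followed by $g$, gives a pairing $[V]\otimes N\to T$. The resulting composite
\begin{equation}\label{eqn:cauchy}
[V]\otimes T\to[V]\otimes N\otimes[U]\to[U]\otimes T
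\end{equation}
is of trace class, since $T$ is invertible. It factors through the left side of \eqref{eqn:support} for $X=V\times U$ and $\phi(a,w)=w$.

Since $a=w$ on $Z$, we may replace $\phi$ by $(a,w)\mapsto a$. The new map extends to $V\times\PP^1$, which identifies \eqref{eqn:cauchy} with $(j\otimes\epsilon)\circ\sigma$, where $\sigma$ is the automorphism $(a,w)\mapsto(a,w-a)$ of $[V]\otimes T$. By Lemma~\ref{lem:normal}, $j$ is of trace class.

(2) Invert $\theta$. Then $g$ factors through $\sh$, and $\Pi V=\sph$, so the pairing factors through the projection $[V]\otimes N\to N$. In the same way the translation map $[V]\otimes T\to T$ is homotopic to the projection, so $\sigma\simeq\id$. The description of \eqref{eqn:cauchy} now shows that $j$ factors through $[V]\to1$. Thus $j$ is null on reduced motives, and $[\DD]=\colim_{r<1}[\DD_r]\simeq1$. Conversely, $\theta$ becomes invertible when $\DD$ is contracted. The result follows from Lemma~\ref{lem:shape}.
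\end{proof}

\section{Summable Modules and Hodge Realization}\label{S:summable}

We now construct $\cV$ and $R$. We start from $\QQ$-linear objects, because Section~\ref{S:continuity} needs the real numbers to arise as a completion of $\QQ$.

\subsection{Summable modules}

Let $\cP$ be the category of contravariant functors from countable sets to $D(\QQ)$ that take finite disjoint unions to products. We think of $F(J)$ as the complex of bounded $J$-indexed families in $F$. Limits and colimits in $\cP$ are pointwise. The unit sends $J$ to the ring $\QQ(J)$ of functions $J\to\QQ$ with finite image, and the sheaf tensor product is
\begin{equation}\label{eqn:tensor}
(F\otimes F')(J)=F(J)\otimes_{\QQ(J)}F'(J).
\end{equation}
The free objects satisfy $\QQ[J]\otimes\QQ[J']=\QQ[J\times J']$. A filtered union of Banach spaces defines an object of $\cP$, whose value on $J$ consists of the families that are bounded in one of the Banach spaces. In particular $\RR$ and $\CC$ are commutative algebras in $\cP$.

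Write $F^\NN=\iHom(\QQ[\NN],F)=F(-\times\NN)$. It has shift operators $(tx)_n=x_{n+1}$ and $(\tau x)_n=x_{n-1}$, where $x_{-1}=0$. For a scalar $q$, put
\[
\sK_qF=\cofib(1-q\tau:F^\NN\to F^\NN).
\]
The class of $x$ in $\sK_qF$ is a formal sum $\sum q^{-n}x_n$. Inclusion at $n=0$ gives a map $F\to\sK_qF$. Since $t(1-q\tau)=t-q$, the fibre of this map is the fibre of $t-q$ on $F^\NN$, mapping to $F$ by evaluation at $0$.

\begin{defn}
An object $F\in\cP$ is \textbf{summable} if $t-2$ is invertible on $F^\NN$, or equivalently if $F\simeq\sK_2F$.
\end{defn}

Filtered unions of Banach spaces are summable, by the geometric series. Summable objects are closed under limits and colimits.

\begin{lem}\label{lem:G}
The functor $\sG F=\colim_m\sK_2^mF$ is a symmetric monoidal localization of $\cP$ onto the summable objects, and $\sG(1)\simeq\RR$.
\end{lem}
\begin{proof}
Addition on $\NN$ makes $\QQ[\NN]$ a commutative algebra, and hence also $Q=\QQ[\NN]/(t-2)$. An object $F$ is summable if and only if $\iHom(Q,F)=0$. If $I$ is the fibre of $1\to Q$, then $\sK_2=\iHom(I,-)$.

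The map $Q\otimes I\to Q$ is null and $\iHom(Q,-)$ preserves colimits, so $\sG F$ is summable. The fibre of each map $F\to\sK_2F$ is a $Q$-module. A $Q$-module $M$ is a retract of $Q\otimes M$, so it has no nonzero maps to summable objects. Hence $\sG$ is the localization at the tensor ideal generated by $Q$.

Since $\RR$ is summable, it remains to prove $\sK_2(1)\simeq\RR$, that is, the exactness of
\[
0\to\QQ(J\times\NN)\xrightarrow{1-2\tau}\QQ(J\times\NN)\xrightarrow{\sum2^{-n}x_n}\ell^\infty(J;\RR)\to0 .
\]
Injectivity is clear, and surjectivity follows from binary expansions. Suppose that $x$ is in the kernel of the sum. After scaling, $x$ is bounded with integer values. Then
\[
y_n=\sum_{k\leq n}2^{n-k}x_k=-\sum_{k>n}2^{n-k}x_k
\]
is integral by the first formula and bounded by the second, and $(1-2\tau)y=x$.
\end{proof}

\begin{defn}\label{defn:V}
Let $\cG$ be the symmetric monoidal category of summable modules over $\CC=\sG(\QQ(i))$. Let $P_m\in\cG$ be the union over $r<1$ of the Banach spaces of families $(a_\alpha)_{\alpha\in\NN^m}$ with $|a_\alpha|=O(r^{|\alpha|})$. We define $\cV\subseteq\cG$ to be the subcategory generated by the $P_m$ for $m\geq0$.
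\end{defn}

The unit $\CC=P_0$ is compact, with endomorphism ring $\CC$.

Put $q_j=2^{1/2^j}$. For $V\in\cG$ and $N\geq1$, the operator $t^N-2$ is invertible on $V^\NN$, as one sees by splitting $\NN$ into residue classes. Hence so is $t-q_j$, and $V\simeq\sK_{q_j}V$. This gives summation maps $\mathrm{sum}_{q_j}:V^\NN\to V$, natural in $V$. Let $\bE\in\cG$ be the free object on a bounded sequence $(e_n)$, so that $\iHom(\bE,V)=V^\NN$.

\begin{lem}\label{lem:kunneth}\hfill
\begin{enumerate}
\item The product map $P_m\otimes P_n\to P_{m+n}$ is an equivalence in $\cG$.
\item The dual $P_m^\vee$ in $\cG$ is $\cO(\DD^m)$, where a family is bounded if it is bounded on compact sets.
\item Let $C=\CC\{z_1,\dots,z_m\}$ be the algebra of convergent power series, viewed in $\cP$. Then $\sG L_{C/1}$ is the free $C$-module on $dz_1,\dots,dz_m$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $V\in\cG$ and $q=q_j$, define
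\[
\iota:\bE\otimes V\to V^\NN,\quad e_n\otimes v\mapsto(\delta_{nk}v)_k,\qquad
\pi:V^\NN\xrightarrow{(v_n)\mapsto(e_n\otimes v_n)}(\bE\otimes V)^\NN\xrightarrow{\mathrm{sum}_q}\bE\otimes V .
\]
Let $y_{nk}=-q^{n-k}$ for $n<k$, and $y_{nk}=0$ otherwise. This is a bounded function, and $(1-q\tau)y=\delta_{nk}-\delta_{n0}q^{-k}$, where $\tau$ shifts $n$. So for every $W\in\cG$, the endomorphism $(w_k)_k\mapsto(\mathrm{sum}_q(\delta_{nk}w_k)_n)_k$ of $W^\NN$ is multiplication by $q^{-k}$. Taking $W=V$ shows that $\iota\pi$ is multiplication by $q^{-k}$. Taking $W=\bE\otimes V$, and using $\delta_{nk}e_n=\delta_{nk}e_k$, shows the same for $\pi\iota$.

Thus $\iota$ induces an equivalence on the sequential colimits along $q_1^{-k},q_2^{-k},\dots$. For $V=P_m$, the colimit of the objects $V^\NN$ is $P_{1+m}$, because $\prod_{i\geq j}q_i=q_{j-1}$ tends to $1$. The case $m=0$ gives $P_1\simeq\colim\bE$, and the general case then gives $P_1\otimes P_m\simeq P_{1+m}$.

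(2) We have $P_m=\colim\bE^{\otimes m}$, so $P_m^\vee(J)$ is the derived limit of the spaces $\ell^\infty(J\times\NN^m)$ along the maps $q_j^{-|\alpha|}$. This tower is interleaved with a tower of Banach spaces $\ell^1(\NN^m;\ell^\infty(J))$ with dense transition maps, so $\lim^1$ vanishes. The limit is as stated, by the Cauchy estimates.

(3) The algebra $C$ is a colimit of copies of $P_m$ along rescalings, so $C\otimes C=\CC\{z,z'\}$ in $\cG$ by (1). The Koszul complex of the elements $z_i-z_i'$ on this algebra resolves $C$, since divided differences preserve boundedness. Thus $C$ is an idempotent algebra over $\sG(\QQ(i)[z])$, and its relative cotangent complex vanishes.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $F$ be a $\CC$-module in $\cP$. Suppose that for all $m$ and all $r<1$, the function $r^{|\alpha|}$ on $\NN^m$ annihilates $\pi_*F(\NN^m)$. Then $(\sG F)(\pt)=0$.
\end{lem}
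\begin{proof}
Multiplication by $(q_{j+1}/q_j)^n$ defines a transformation $\sK_{q_j}\to\sK_{q_{j+1}}$ under the identity functor. The complex $(\sK_q^mF)(\pt)$ is a Koszul complex, with an $(m+1)$-step filtration whose graded pieces are sums of shifts of $F(\NN^m)$. By hypothesis, $(\sK_{q_j}^mF)(\pt)\to(\sK_{q_{j+1}}^mF)(\pt)$ is zero on the homotopy groups of the graded pieces. A composite of $m+1$ such maps is therefore zero on homotopy groups.

For $\sG F$ in place of $F$, all these maps are equivalences. Hence $(\sK_2^mF)(\pt)\to(\sG F)(\pt)$ is zero on homotopy groups for every $m$, and the result follows by passing to the colimit.
\end{proof}

\subsection{Hodge realization}

For a Fr\'echet space $W$, let $W'\in\cG$ be its dual, with the equicontinuous families as bounded families. By the open mapping and Hahn--Banach theorems, $W\mapsto W'$ preserves exact complexes. It takes countable products to direct sums, and $\cO(\DD^m)'=P_m$.

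Let $\cA(X)$ be the complex of smooth complex-valued forms on $X$. Give $\cA(X)'$ the filtration dual to the Hodge filtration, so that $F^1=0$ and $\gr^{-n}=\cA^{n,\bullet}(X)'[n]$.

\begin{prp}\label{prp:R}
There is a colimit-preserving symmetric monoidal functor $R:\cM\to\cH$ with $R[X]=(\Pi X,\cA(X)')$. If $R_*$ is its right adjoint, then $(R_*R(1/\theta))_n\simeq\Omega^n[n]$ for all $n$.
\end{prp}
\begin{proof}
The \v Cech complex of $\cA^{n,k}$ for a countable open cover is an exact complex of Fr\'echet spaces. So $X\mapsto\cA(X)'$ is a cosheaf, and extends to a colimit-preserving functor $\cX\to\Fil\cG$. The exterior product of currents makes it lax symmetric monoidal.

By the Dolbeault lemma, $\gr^{-n}\cA(\DD^m)'\simeq\Omega^n(\DD^m)'[n]$ is a finite sum of copies of $P_m[n]$. Polydiscs generate $\cX$, so the functor takes values in $\Fil\cV$, and it is symmetric monoidal by Lemma~\ref{lem:kunneth}(1). After forgetting the filtration it contracts $\DD$, by the Poincar\'e lemma. Lemma~\ref{lem:shape} then gives a symmetric monoidal equivalence $\Pi X\otimes\CC\simeq\cA(X)'$. This defines $R$ on $\cX$.

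If $X$ is compact, its Dolbeault cohomology is finite-dimensional, so
\begin{equation}\label{eqn:compact}
\gr^{-n}R[X]\simeq\bigoplus_kH^k(X,\Omega^n)^*[n+k].
\end{equation}
In particular $R(T)$ is $S^2$ with a single graded piece in degree $-1$, which is invertible. By descent and monoidality, blowup excision reduces to the case of a point in a polydisc, and by excision to the case of a point in a projective space. There all four manifolds have Hodge cohomology only in bidegrees $(n,n)$, so the claim follows from its topological counterpart. Thus $R$ factors through $\cM$.

The object $R(T^n\otimes1/\theta)$ has $K=0$ and $F^{-n}=\CC[2n]$, and all its other terms vanish. So the $n$th level of $R_*R(1/\theta)$ is $X\mapsto\hom(\cA^{n,\bullet}(X)',\CC)[n]$. The natural map from $\Omega^n[n]$ to this sheaf is an equivalence on polydiscs by Lemma~\ref{lem:kunneth}(2).
\end{proof}

\section{Automatic Continuity}\label{S:continuity}

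We now bound the cohomology theory represented by $H=\Sigma^\infty\cO$.

\begin{thm}\label{thm:retract}
For every $n\in\ZZ$, the sheaf $H_n$ is a retract of $\Omega^n[n]$.
\end{thm}

Call a map of $\cO$-modules in $\cX$ a \emph{motivic equivalence} if $\Sigma^\infty$ inverts it. The theorem will be deduced, at the end of the section, from the following result.

\begin{prp}[Automatic continuity]\label{prp:continuity}
The map $L_{\cO/\QQ}\to\Omega^1$ induced by the de Rham differential is a motivic equivalence.
\end{prp}

This map is very far from being an equivalence of sheaves: over a point, its source is $\Omega^1_{\CC/\QQ}$ and its target is $0$.

\subsection{Cauchy's formula}

Let $\cO_m(X)$ be the space of germs of holomorphic functions along $X\times\overline\DD{}^m\subseteq X\times\CC^m$. The $\cO$-module $\cO_m$ is flat, by Cartan's Theorem B and the flatness of projections.

\begin{lem}\label{lem:cauchy}
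The product map $\phi:\cO_m\otimes_\cO\cO_n\to\cO_{m+n}$ is a motivic equivalence.
\end{lem}
\begin{proof}
By induction we may assume $m=1$. For an $\cO$-module $F$, define an $\cO$-module $\cT F$ by
\[
(\cT F)(X)=\Gamma(X\times\PP^1,F\otimes\omega_{\PP^1})[1].
\]
Write $F^Y=F(-\times Y)$, and let $w$ be the coordinate on $\PP^1$. Using the basis $dw/w$, we have
\[
\cT F=\cofib\big((w,w^{-1}):F^{\PP^1\setminus\infty}\oplus F^{\PP^1\setminus0}\to F^{\CC^\times}\big).
\]
The constant sections define a natural map $\eta:F\to\cT F$.

\emph{If $F=E_0$ for an $H$-module $E$, then $\eta$ has a retraction.} By Mayer--Vietoris, a homotopy between $0$ and $\infty$ in $[\PP^1]$ gives a map $\gamma:1\to[\CC^\times]$ whose images in $[\PP^1\setminus\infty]$ and $[\PP^1\setminus0]$ are the points $0$ and $\infty$. The induced $\cO$-linear map $\gamma^*:F^{\CC^\times}\to F$ is the identity on constants. It kills the two summands above, since $w$ vanishes at $0$ and $w^{-1}$ vanishes at $\infty$. So it induces a retraction $\rho:\cT F\to F$.

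\emph{There is a map $\kappa:\cO_{1+n}\to\cT(\cO_1\otimes_\cO\cO_n)$ with $\cT(\phi)\kappa\simeq\eta$ and $\kappa\phi\simeq\eta$.} We represent sections of $\cT$ by \v Cech cocycles for covers of $X\times\PP^1$ consisting of $\{1<|w|\leq\infty\}$ and a neighbourhood of $\{|w|\leq1\}$. For a section $f(z,y)$ of $\cO_{1+n}$, where $z$ is the first variable, put
\[
\kappa(f)=\frac{dw}{w-z}\otimes f(w,y).
\]
Then
\[
\frac{f(w,y)}{w-z}\,dw-f(z,y)\,\frac{dw}w=\frac{f(w,y)-f(z,y)}{w-z}\,dw+\frac{zf(z,y)}{w(w-z)}\,dw .
\]
The first term on the right is holomorphic near $|w|\leq1$, and the second on $1<|w|\leq\infty$. Both are $\cO$-linear in $f$ and natural in $X$, so they give a homotopy $\cT(\phi)\kappa\simeq\eta$. We also have $\kappa\phi(f\otimes f')=\frac{f(w)\,dw}{w-z}\otimes f'$. Hence the same identity for $n=0$, tensored with $f'$, gives $\kappa\phi\simeq\eta$.

Now let $F=E_0$ as above. Every map $\beta:\cO_1\otimes_\cO\cO_n\to F$ equals $\rho\,\cT(\beta)\,\kappa\,\phi$, and every map $\alpha:\cO_{1+n}\to F$ equals $\rho\,\cT(\alpha\phi)\,\kappa$. So composition with $\phi$ is a bijection on homotopy classes of maps to $F$. Since $E$ is arbitrary, $\Sigma^\infty\phi$ is an equivalence.
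\end{proof}

\subsection{Bounded families of holomorphic functions}

For a countable set $J$, let $\cB(J)$ be the sheaf of locally uniformly bounded $J$-indexed families of holomorphic functions. It is an $\cO$-algebra under termwise multiplication. Taking Taylor coefficients identifies $\cO_m$ with an ideal of $\cB(\NN^m)$, and
\begin{equation}\label{eqn:telescope}
\cO_m\simeq\colim\big(\cB(\NN^m)\xrightarrow{q_1^{-|\alpha|}}\cB(\NN^m)\xrightarrow{q_2^{-|\alpha|}}\cdots\big).
\end{equation}

\begin{lem}\label{lem:etale}
For $\cB=\cB(\NN^m)$, we have $\Sigma^\infty(\cO_m\otimes_\cB L_{\cB/\cO})=0$.
\end{lem}
\begin{proof}
For a $\cB$-bimodule $M$, write $\mathrm{HH}(M)=\cB\otimes_{\cB\otimes_\cO\cB}M$. We have bimodule maps $\cO_m\otimes_\cO\cO_m\to\cO_{2m}\to\cO_m$, where the second restricts a family to the diagonal of $\NN^m\times\NN^m$. The first is a motivic equivalence by Lemma~\ref{lem:cauchy}. The second has a bimodule section, given by extension by zero. Consider
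\[
\cO_m\otimes_\cB\cO_m=\mathrm{HH}(\cO_m\otimes_\cO\cO_m)\xrightarrow{\ a\ }\mathrm{HH}(\cO_m)\xrightarrow{\ b\ }\cO_m ,
\]
where $b$ is the augmentation. We have just seen that $\Sigma^\infty a$ is a split epimorphism. The composite $ba$ is the multiplication, which is an equivalence by \eqref{eqn:telescope}. Hence $a$ and $b$ are motivic equivalences. By the Hodge decomposition of Hochschild homology in characteristic $0$, the fibre of $b$ has $\cO_m\otimes_\cB L_{\cB/\cO}[1]$ as a direct summand.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:continuity}]
The formula for $\sG$ makes sense for product-preserving functors with values in $\cO$-modules, and it commutes with colimit-preserving functors applied to the values. For any $\cO$-module $M$, the functor $J\mapsto\cB(J)\otimes_\cO M$ is summable.

Put $\Lambda(J)=L_{\cB(J)/\QQ}$. By the Cauchy estimates, termwise differentiation defines a map $\Lambda(J)\to\cB(J)\otimes_\cO\Omega^1$. So the map in question factors as
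\[
L_{\cO/\QQ}=\Lambda(\pt)\to(\sG\Lambda)(\pt)\to\Omega^1 .
\]

The second arrow is an equivalence. Indeed, the stalk of $\cB$ at $0\in\CC^m$ is the algebra $C$ of Lemma~\ref{lem:kunneth}(3). Since $\QQ(J)$ is ind-\'etale over $\QQ$, formula \eqref{eqn:tensor} identifies the stalk of $\Lambda$ with the cotangent complex of $C$ in $\cP$. Now apply that lemma.

For the first arrow, put $\Lambda'(J)=L_{\cB(J)/\cO}$. The first term of the transitivity sequence
\[
\cB(J)\otimes_\cO L_{\cO/\QQ}\to\Lambda(J)\to\Lambda'(J)
\]
is summable, so the cofibre of the first arrow is $(\sG\Lambda')(\pt)$. Let $F(J)$ be a fixed stalk of a fixed level of $\Sigma^\infty\Lambda'(J)$. Then $F$ is a $\CC$-module in $\cP$, and by Lemma~\ref{lem:stalks} it suffices to show that $(\sG F)(\pt)=0$. By Lemma~\ref{lem:etale} and \eqref{eqn:telescope}, the sequential colimit of $F(\NN^m)$ along the maps $q_j^{-|\alpha|}$ vanishes. So every element of $\pi_*F(\NN^m)$ is killed by $q_{j}^{-|\alpha|}=\prod_{i>j}q_i^{-|\alpha|}$, for every $j$. We conclude by Lemma~\ref{lem:vanish}.
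\end{proof}

\subsection{Hodge cohomology}

Let $c:T\to(\cO/\QQ)[1]\xrightarrow{d}\Omega^1[1]$. Up to a nonzero scalar, this is the Chern class of $\cO(1)$ in Hodge cohomology.

\begin{lem}\label{lem:omega}
The class $c$ induces an equivalence $H\otimes T\simeq\Sigma^\infty\Omega^1[1]$.
\end{lem}
\begin{proof}
Work rationally, and let $I$ be the fibre of $1\to H$. By Lemma~\ref{lem:Gm}, $I\simeq T[-2]$. By Proposition~\ref{prp:continuity}, it suffices to show that the map $H\otimes I[1]\to L_{H/1}$ induced by the universal derivation is an equivalence.

By Theorem~\ref{thm:alg}(3), the augmentation ideal of $\Sym I$ is $I\otimes\Sym I$. Therefore the algebra map $1\otimes_{\Sym I}1\to H$, given by the nullhomotopy of $I\to1\to H$, is an equivalence. The map in question is thus a base change of the corresponding map for $\Sym I\to1$. That map is the standard equivalence $I[1]\simeq L_{1/\Sym I}$.
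\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
We work with $\ZZ$-graded objects, and write $\langle n\rangle$ for the shift of weight by $n$. Consider the graded algebra
\[
\Omega^\star=\Sym_\cO(\Omega^1[1]\langle1\rangle)=\bigoplus_n\Omega^n[n]\langle n\rangle .
\]
Let $\mathcal N$ be the symmetric monoidal localization of the category of graded $\Omega^\star$-modules that imposes blowup excision and inverts $c:\Omega^\star\otimes T\langle1\rangle\to\Omega^\star$. The module $\Omega^\star$ is already local. Indeed, it has blowup excision by Proposition~\ref{prp:R}, and it is $c$-local by the K\"unneth formula for the Hodge cohomology of $X\times\PP^1$.

Since $T$ is invertible in $\mathcal N$, the functor $\Mod_\cO(\cX)\to\mathcal N$ extends to a symmetric monoidal functor $\mu:\Mod_H(\cM)\to\mathcal N$.

In the other direction, Lemma~\ref{lem:omega} gives $\Sigma^\infty\Omega^\star\simeq\bigoplus_{n\geq0}H\otimes T^n\langle n\rangle$. Inverting $c$ gives the same sum over all $n\in\ZZ$. Extension of scalars identifies $\Mod_H(\cM)$ with the graded modules over this algebra, the inverse being the weight zero part. So $\Sigma^\infty$ induces a symmetric monoidal functor $\lambda:\mathcal N\to\Mod_H(\cM)$ under $\Mod_\cO(\cX)$.

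The universal property of $\cM$ gives $\lambda\mu\simeq\id$. Hence $H_n(X)$ is a retract, naturally in $X$, of
\[
\hom_{\mathcal N}(\Omega^\star\otimes X,\ \Omega^\star\otimes T^n)\simeq\hom_{\mathcal N}(\Omega^\star\otimes X,\ \Omega^\star\langle-n\rangle)\simeq\Gamma(X,\Omega^n)[n].\qedhere
\]
\end{proof}

\section{The Classification}\label{S:class}

We need one more elementary fact.

\begin{lem}\label{lem:end}
For $n\geq0$, every endomorphism of the sheaf of abelian groups $\Omega^n$ on $\Man$ is a complex scalar.
\end{lem}
\begin{proof}
Every $n$-form is locally a sum of pullbacks of $z_0\,dz_1\cdots dz_n$, so an endomorphism is determined by the image $\omega\in\Omega^n(\CC^{n+1})$ of this form. Doubling any one coordinate doubles $\omega$, so $\omega=\sum_ia_iz_i\,dz_0\cdots\widehat{dz_i}\cdots dz_n$ with constants $a_i$. Invariance under translations of $z_i$ gives $a_i=0$ for $i>0$.
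\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmX:main}]
By Lemma~\ref{lem:stalks} and Theorem~\ref{thm:discs}(1), $\cM$ is generated by sequential colimits along trace-class maps. By Lemma~\ref{lem:monadic}, it suffices to check three properties of $R_*$.

\emph{It preserves colimits.} By Lemma~\ref{lem:trace}, the stalk of $(R_*E)_n$ at $0\in\CC^m$ is
\[
\colim_{r\to0}\hom(R[\DD_r^m],R(T^n)\otimes E)\simeq\hom\big(1,\colim_{r\to0}(R[\DD_r^m])^\vee\otimes R(T^n)\otimes E\big).
\]
Here we use that the unit of $\cH$ is compact, which also shows that this expression preserves colimits in $E$.

\emph{It is conservative.} We must show that the image of $R$ generates $\cH$. The map $\theta$ acts on $(K,F)$ by the identity of $K$ and the transition maps of $F$. So $\cH[\theta^{-1}]\simeq\Sp$, and this subcategory is generated by $R(1[\theta^{-1}])$. For any $E\in\cH$, the object $E/\theta$ is the sum of the graded pieces of $E$, each placed in a single filtration degree. In particular, $P_m$ placed in any single degree is a summand of a twist of $R([\DD^m]/\theta)$. Hence all objects $E/\theta$ lie in the subcategory generated by the image. So does every $E$, by Lemma~\ref{lem:theta}.

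\emph{The map $1\to R_*1$ is an equivalence.} After inverting $\theta$, this follows from Theorem~\ref{thm:discs}(2), since $R_*$ preserves colimits. Modulo $\theta$, it is a map $H\to R_*R(1/\theta)$ by Theorem~\ref{thm:cofibre}. By Proposition~\ref{prp:R}, its levels are maps $u_n:H_n\to\Omega^n[n]$.

For $n<0$ both sides vanish, by Theorem~\ref{thm:retract}. The map $u_0$ is nonzero because it is compatible with the maps from $1$. Since $u_0=\iHom(T^n,u_n)$, also $u_n\neq0$ for $n\geq0$. By Lemma~\ref{lem:end}, the endomorphism ring of $\Omega^n$ is a field. So the nonzero retract $H_n$ is all of $\Omega^n[n]$, and $u_n$ is an equivalence. We conclude by Lemma~\ref{lem:theta}.
\end{proof}

Below, $\Shv(S)$ denotes the category of sheaves of spectra on the topological space $S$.

\begin{proof}[Proof of Theorem~\ref{thmX:rel}]
Consider the colimit-preserving symmetric monoidal functor
\[
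\pi^*:\Shv(S;\cM)=\Shv(S)\otimes\cM\to\cM(S),\qquad \sph[U]\otimes[Y]\mapsto[U\times Y].
\]
Its right adjoint is given by $(\pi_*E)(U)_n(Y)=E_n(U\times Y)$. Since $\Shv(S)\otimes\Shv(Y)=\Shv(S\times Y)$, Lemma~\ref{lem:stalks} shows that $\pi_*$ is conservative and preserves colimits. The same description shows that stalks detect equivalences in $\Shv(S;\cM)$.

If $\overline V\subseteq U$, then $\sph[V]\to\sph[U]$ is of trace class in $\Shv(S)$. This is witnessed by the constant sheaf $N$ on $\overline V$, with the maps $\sph[V]\otimes N=\sph[V]\to1$ and $1\to N=N\otimes\sph[U]$. So Lemma~\ref{lem:monadic} applies, and
\begin{equation}\label{eqn:modules}
\cM(S)\simeq\Mod_{\cD_S}(\Shv(S;\cM)),\qquad\text{where }\cD_S=\pi_*1:U\mapsto[U]^\vee .
\end{equation}

The category $\Shv(S)$ is dualizable \cite{Volpe}, so tensoring with it preserves fibre products and fully faithful functors. Theorem~\ref{thmX:main} therefore gives
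\[
\Shv(S;\cM)\simeq\Shv(S)\times_{\Shv(S;\cV)}\Shv(S;\Fil\cV),
\]
and it remains to identify the components of $\cD_S$. Its stalks are $\colim_{r\to0}[\DD_r^m]^\vee$. By Lemma~\ref{lem:trace}, a colimit-preserving symmetric monoidal functor $\rho$ takes this to $\colim(\rho[\DD_r^m])^\vee$. So the first component is the constant sheaf $\sph$. The second component, viewed in $\Shv(S;\Fil\cG)$, is the sheaf $U\mapsto(\cA(U)')^\vee$. The pairing of forms with currents gives a map of filtered algebras from $\Omega_S^{\geq*}$ to this sheaf. It is an equivalence on polydiscs by Lemma~\ref{lem:kunneth}(2).
\end{proof}

\begin{rmk}
Taking global sections gives, for every complex manifold $X$,
\[
\hom([X],1(n))\simeq\hom(\Pi X,\sph)\times_{\Gamma(X,\CC)}\Gamma(X,\Omega^{\geq n}).
\]
Up to the normalization by $(2\pi i)^n$, this is the Hodge filtered stable cohomotopy of \cite{HQ}.
\end{rmk}

\section{Applications}\label{S:apps}

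\subsection{Motives of compact manifolds}

\begin{proof}[Proof of Theorem~\ref{thmX:compact}]
The finite objects form a thick subcategory of $\cH$, which contains $R([X]\otimes T^n)$ for compact $X$ by \eqref{eqn:compact}. Conversely, let $(K,F)$ be finite. For $n\gg0$ we have $F^{-n}\simeq K\otimes\CC$, which gives a map $K\otimes1(n)\to(K,F)$. Its cofibre has underlying spectrum $0$ and finitely many nonzero terms, all perfect. It is therefore a finite extension of shifts and twists of $1/\theta$. So $(K,F)$ lies in the thick subcategory generated by the $T^n$. This proves the first part.

Any map $[X]_\QQ\to[Y]_\QQ$ preserves the Hodge filtration on homology, so it induces a morphism of Hodge structures. For compact K\"ahler manifolds the Hodge spectral sequence degenerates, so each filtered complex is the sum of its shifted filtered homology groups. A morphism of Hodge structures thus gives a map of rational spectra and a map of filtered complexes. They agree on complex homology, so they are homotopic over $\CC$, and together they define a map in $\cH$. If the morphism is an isomorphism, both components are equivalences.
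\end{proof}

\subsection{The six operations}

We use the six operations on sheaves of spectra on locally compact Hausdorff spaces \cite{Volpe}, and write $f^{-1}$ and $f_!^{\mathrm{top}}$ for the pullback and the direct image with proper supports.

\begin{proof}[Proof of Theorem~\ref{thmX:six}]
(1) Under \eqref{eqn:modules}, the functor $f^*$ is $f^{-1}$ followed by extension of scalars along $f^{-1}\cD_S\to\cD_X$. Define $f_!$ as the composite
\[
\cM(X)\to\Mod_{f^{-1}\cD_S}(\Shv(X;\cM))=\Shv(X)\otimes_{\Shv(S)}\cM(S)\xrightarrow{f_!^{\mathrm{top}}\otimes\id}\cM(S),
\]
where the first arrow is restriction of scalars. The stated properties follow from those of $f_!^{\mathrm{top}}$.

(2) Put $X'=X\times_SS'$. We have $\Shv(X')=\Shv(X)\otimes_{\Shv(S)}\Shv(S')$, and $f'^{\,\mathrm{top}}_!=f^{\mathrm{top}}_!\otimes\id$ under this identification. So it suffices to show that $\cD_X\otimes_{\cD_S}\cD_{S'}\to\cD_{X'}$ is an equivalence on stalks; this gives the K\"unneth formula, with $f'_!=f_!\otimes\id$.

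By Lemma~\ref{lem:trace}, the functor $(X,x)\mapsto\cD_{X,x}$ takes products of germs to tensor products. A germ of submersion is a projection, so this functor takes base changes of submersions to pushouts. Now let $S=(\CC^n,0)$. The diagonal $S\to S\times S$ is the fibre of the difference map $S\times S\to\CC^n$, and $X'$ is the fibre of the composite $X\times S'\to\CC^n$. Both maps are submersions. By cancellation of pushouts, the fibre product $X'=(X\times S')\times_{S\times S}S$ is also taken to a pushout, as required.

(3) Let $\pi_1,\pi_2:X\times_SX\to X$ be the projections and $\Delta$ the diagonal. Under the K\"unneth equivalence, $\pi_{1\sharp}=\id\otimes f_\sharp$ and $\pi_{2!}=f_!\otimes\id$. Hence $f_\sharp\pi_{2!}\simeq f_!\pi_{1\sharp}$. As in \cite[\S5]{Magen}, composing with $\Delta_!$ gives
\[
f_\sharp\simeq f_!\pi_{1\sharp}\Delta_!\simeq f_!(\omega_f\otimes-),\qquad\omega_f\coloneqq\pi_{1\sharp}\Delta_!1 .
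\]

By (1) and (2), the formation of $\omega_f$ commutes with base change and with restriction to open subsets of $X$. Let $p:G\to\pt$ be a complex Lie group of dimension $d$. The automorphism $(x,y)\mapsto(x,x^{-1}y)$ shows that $\omega_p\simeq p^*W$, for an object $W\in\cM$ that depends only on $d$. Taking $G=\CC^d$, we see that every $\omega_f$ is locally the pullback of $W$.

Taking $G$ to be a compact torus gives $[G]\simeq p_*p^*W\simeq W\otimes[G]^\vee$. Since $1$ is a summand of $[G]^\vee$, the object $W$ is a summand of $[G]$, so it is finite by Theorem~\ref{thmX:compact}. Now compare Poincar\'e polynomials in this equivalence. The underlying spectrum of $W$ has the homology of $S^{2d}$ over every field, and $\gr W$ is $\CC[2d]$ in degree $-d$. Thus $W\simeq T^d$. In particular $\omega_f$ is invertible, and the formula for $f^!$ follows by passing to right adjoints.
\end{proof}

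\appendix
\section{Miscellaneous Categorical Results}\label{S:app}

The following facts are standard; see \cite[Lecture VIII]{Complex} for trace-class maps. Here $\rho:\mathcal C\to\mathcal C'$ is a colimit-preserving symmetric monoidal functor between stable presentably symmetric monoidal categories, with right adjoint $\rho_*$.

A map $X\to Y$ is of \emph{trace class} if it is a composite $X\to X\otimes N\otimes Y\to Y$ for some maps $1\to N\otimes Y$ and $X\otimes N\to1$. One may always take $N=X^\vee$.

\begin{lem}\label{lem:trace}
Let $E\in\mathcal C'$.
\begin{enumerate}
\item If $X_0\to X_1\to\cdots$ are of trace class in $\mathcal C$, then $\colim\rho X_k\otimes E\simeq\colim\iHom(\rho(X_k^\vee),E)$.
\item If $X_0\gets X_1\gets\cdots$ are of trace class in $\mathcal C$, then $\colim\rho(X_k^\vee)\otimes E\simeq\colim\iHom(\rho X_k,E)$.
\end{enumerate}
\end{lem}
\begin{proof}
For a trace-class map $X\to Y$, contraction with a witness $1\to X^\vee\otimes Y$ gives maps
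\[
\iHom(\rho(X^\vee),E)\to\rho Y\otimes E\quad\text{and}\quad\iHom(\rho Y,E)\to\rho(X^\vee)\otimes E .
\]
Their composites with the natural comparison maps, in either order, are the transition maps.
\end{proof}

\begin{lem}\label{lem:monadic}
Suppose that $\mathcal C$ is generated by sequential colimits along trace-class maps, and that $\rho_*$ is conservative and preserves colimits. Then $\mathcal C'\simeq\Mod_{\rho_*1}(\mathcal C)$.
\end{lem}
\begin{proof}
For such a generator $X=\colim X_k$, Lemma~\ref{lem:trace}(1) gives
\[
X\otimes\rho_*E\simeq\colim\iHom(X_k^\vee,\rho_*E)\simeq\rho_*\colim\iHom(\rho(X_k^\vee),E)\simeq\rho_*(\rho X\otimes E).
\]
So the projection formula holds for all objects, and the result follows from the Barr--Beck--Lurie theorem in the form of \cite[Proposition 5.29]{MNN}.
\end{proof}

\begin{lem}\label{lem:theta}
Let $\theta:I\to1$ be a map in $\mathcal C$ with $I$ invertible. Then $\theta^2$ is null on $1/\theta$. For $E\in\mathcal C$, the localization $E[\theta^{-1}]$ is the sequential colimit along $\theta$, and the cofibre of $E\to E[\theta^{-1}]$ is a colimit of extensions of twists of $E/\theta$. In particular, $E=0$ if $E/\theta=0$ and $E[\theta^{-1}]=0$.
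\end{lem}
\begin{proof}
The swap of $I\otimes I$ is a unit of $\pi_0\End(1)$, so $\theta\otimes I$ and $I\otimes\theta$ agree up to a unit. Hence $\theta\otimes1/\theta$ vanishes on the bottom cell of $1/\theta$ and after projection to the top cell, so its square is null. It follows that $\theta$ is invertible on the sequential colimit. The remaining statements follow by filtering this colimit.
\end{proof}

\end{document}
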